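# Inference in low temperature Ising models on high dimensional lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the nearest neighbour Ising model on $\mathbb Z^d$, $d\ge5$, approaches its critical point from the low temperature side. The susceptibility has order $(\theta-\theta_c)^{-1}$, the correlation length has order $(\theta-\theta_c)^{-1/2}$, and the specific heat is bounded and discontinuous at $\theta_c$. The same exponents hold for $d=4$. The specific heat is the Fisher information of the limiting Gaussian experiment, so these results also govern estimation and testing near the transition. The proofs rest on a new inequality, valid for $d\ge3$, which bounds the truncated two point function using the capacity of a random walk in the random current expansion.

## 1. Introduction

The Ising model is an exponential family of dependent signs, and the information that one sample carries about its inverse temperature $\theta$ changes at the phase transition. For dense regular graphs, Xu and Mukherjee [25] describe this change through Le Cam's limits of experiments. At low temperature their limit is a Gaussian shift with Fisher information $m^2\chi$ per spin, where $m$ is the magnetization and $\chi$ the susceptibility. Near the critical point $m^2$ vanishes and $\chi$ diverges at matching rates, so the information stays bounded and jumps. They ask what happens on graphs that are not dense. Sparse inhomogeneous random graphs at high temperature have since been treated in [18].

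On the lattice $\mathbb Z^d$ the Fisher information is the specific heat, and the question is a classical one: Landau theory predicts the dense behaviour for $d\ge5$. On the high temperature side this is known for the susceptibility [2, 20], the specific heat [23] and the correlation length [8]. On the low temperature side, Aizenman and Fernández [5] found the order of $m$ in 1986, and truncated correlations decay exponentially at each fixed temperature [6]. We know of no earlier upper bound with the predicted exponent for the low temperature susceptibility, correlation length or specific heat. The obstacle is that deleting edges can increase truncated correlations, which defeats the usual diagrammatic estimates.

This paper proves all three bounds, with matching lower bounds. In the traditional notation, $\gamma'=1$, $\nu'=1/2$ and $\alpha'=0$ for all $d\ge4$. For $d\ge5$ we also prove that the Fisher information is discontinuous at the critical point. In contrast with dense graphs, the test based on the sample mean is inefficient near this point, although its efficiency stays bounded away from zero.

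## 2. Main results

Section 2.1 defines the model, Section 2.2 the objects in our main inequality, and Section 2.3 the statistical procedures. The theorems appear in Section 2.4. They are compared with the Curie–Weiss model in Section 2.5 and discussed in Section 2.6.

### 2.1 Formal set up

Let $d\ge3$, $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$ and $V=|\Lambda_n|$. Fix all spins outside $\Lambda_n$ to be $+1$. Write $\sigma_A=\prod_{x\in A}\sigma_x$, and set
$$H=\sum_{e\cap\Lambda_n\ne\emptyset}\sigma_e,\qquad M=\sum_{x\in\Lambda_n}\sigma_x,$$
where $e$ runs over nearest neighbour edges. For $\theta>0$ and $h\ge0$ the Ising model on $\{-1,1\}^{\Lambda_n}$ has mass function
$$\exp\big(\theta H+hM-Z_n(\theta,h)\big).$$
Its expectation is $\langle\cdot\rangle_n$, and at $h=0$ its law is $\mathbb P_{\theta,n}$. The limit $\langle\cdot\rangle$ as $n\to\infty$ is the plus state. A semicolon denotes covariance. Define
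$$m=\langle\sigma_0\rangle,\qquad G(x)=\langle\sigma_0;\sigma_x\rangle,\qquad \chi=\sum_xG(x),\qquad \xi^{-1}=-\lim_{r\to\infty}\frac1r\log G(re_1).$$
The critical point is $\theta_c=\inf\{\theta:m(\theta,0)>0\}$, and we put $t=\theta-\theta_c$.

Let $\varepsilon_x=\frac12\sum_{y\sim x}\sigma_x\sigma_y$ and $m'=\partial_\theta m$. At $h=0$ define
$$I(\theta)=\sum_x\langle\varepsilon_0;\varepsilon_x\rangle,\qquad R(\theta)=\frac{(m')^2}{\chi}\quad(\theta>\theta_c).$$
Here $I$ is the Fisher information per spin. For the Curie–Weiss model $m'=m\chi$, so $R$ is the analogue of the quantity with the same name in [25].

Throughout, $|x|$ is the sup norm and $[x]=1+|x|$. Positive constants $c,C$ depend only on $d$, and $a\asymp b$ means $cb\le a\le Cb$.

### 2.2 Capacity and weighted walks

Let $\Gamma$ be the Green function of the graph Laplacian on $\mathbb Z^d$. It is positive definite, and $0<\Gamma(x)\le C[x]^{2-d}$. For a finite set $Z$, define
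$$\mathcal E(f)=\sum_{x,y}f_xf_y\Gamma(x-y),\qquad \operatorname{Cap}(Z)=\max_f\frac{\|f\|_1^2}{\mathcal E(f)},$$
where the maximum is over nonzero $f\ge0$ supported on $Z$. The capacity of a walk is that of its vertex set.

We next recall the backbone weights of [2, 5]. Fix an order on the $2d$ lattice directions and a finite set $B$ of deleted edges. Let $\omega=(\omega_0,\dots,\omega_l)$ be a nearest neighbour walk, of length $|\omega|=l$. The step from $\omega_i$ *examines* the edge it traverses and all earlier edges at $\omega_i$, skipping those that are deleted or already examined. The walk is *$B$-admissible* if it never traverses a deleted or previously examined edge.

Let $\bar\omega=\{b_1,\dots,b_s\}$ be the set of examined edges, and let $\langle\cdot\rangle^B$ be the plus state with the couplings on $B$ set to zero. For a $B$-admissible walk put
$$\rho^B(\omega)=(\tanh\theta)^{|\omega|}\prod_{i=1}^s\Big(1+\tanh\theta\,\langle\sigma_{b_i}\rangle^{B\cup\{b_1,\dots,b_i\}}\Big)^{-1}.\tag{2.1}$$
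Other walks have weight zero. We write $\rho=\rho^\emptyset$. Let $\Omega(x)$ be the set of walks from $0$ that end at their first visit to $x$.

### 2.3 Limits of experiments, estimation and testing

Convergence of experiments, written $\xrightarrow{\rm Exp}$, means finite dimensional convergence in law of the likelihood ratio process under each base parameter [24, Chapter 9]. The maximum likelihood estimator $\hat\theta_n$ solves $\partial_\theta Z_n(\theta,0)=H$.

We test $\theta=\theta_0$ against $\theta=\theta_0+u/\sqrt V$, where $u>0$, at asymptotic level $\alpha$. The Neyman–Pearson test rejects for large $H$, and the mean test rejects for large $M$. Their limiting powers are $\beta_{NP}$ and $\beta_M$. The upper $\alpha$ quantile of $N(0,1)$ is $z_\alpha$.

### 2.4 Statement of main results

#### 2.4.1 A capacity inequality

**Theorem 2.1.** *Let $d\ge3$, $\theta\ge\theta_c$, $h\ge0$ and $(\theta,h)\ne(\theta_c,0)$.*

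*(a) For every $x\neq0$,*
$$G(x)\le\sum_{\omega\in\Omega(x)}\rho(\omega)\exp\Big(-\frac{\theta m^2}{4}\operatorname{Cap}(\omega)\Big),\qquad\text{where }\sum_{\omega\in\Omega(x)}\rho(\omega)\le1.\tag{2.2}$$

*(b) If $d\ge4$, then $G(x)\le e^{-cm^2|x|}$.*

*(c) If $d=3$, then $\chi\le Cm^{-4}\log^4(2/m)$. In particular, $\chi(\theta,0)\le Ct^{-2}\log^4(1/t)$ for small $t>0$.*

#### 2.4.2 The low temperature regime near criticality

**Theorem 2.2.**

*(a) Let $d\ge5$. There is $\delta>0$ such that, for $(t,h)\in[0,\delta]^2\setminus\{(0,0)\}$,*
$$G(x)\le C[x]^{2-d}e^{-cm|x|},\qquad \xi\asymp m^{-1},\qquad \chi\asymp m^{-2},\qquad m\asymp t^{1/2}+h^{1/3}.$$
*In particular, at $h=0$ and $0<t\le\delta$,*
$$\chi\asymp t^{-1},\qquad \xi\asymp t^{-1/2},\qquad m'\asymp t^{-1/2},\qquad R(\theta)\asymp1.$$

*(b) Let $d\ge5$. Then $I(\theta)\asymp1$ for $|t|\le\delta$. Moreover $I(\theta)\to I(\theta_c)$ as $\theta\uparrow\theta_c$, whereas*
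$$\liminf_{\theta\downarrow\theta_c}\big(I(\theta)-R(\theta)\big)\ge I(\theta_c).\tag{2.3}$$
*Hence $I$ is discontinuous at $\theta_c$.*

*(c) Let $d=4$ and $h=0$. As $t\downarrow0$, we have $\chi=t^{-1+o(1)}$, $\xi=t^{-1/2+o(1)}$ and $I=t^{o(1)}$.*

**Remark 2.1.** The order of $m$ goes back to [3, 5], and we recover it along the way. The main new statements are the upper bounds for $\theta>\theta_c$ and the discontinuity.

#### 2.4.3 Inference at low temperature

**Theorem 2.3.** *Let $d\ge4$ and $\theta_0>\theta_c$.*

*(a) $\{\mathbb P_{\theta_0+u/\sqrt V,n}\}_{u\in\mathbb R}\xrightarrow{\rm Exp}\{N(u,I(\theta_0)^{-1})\}_{u\in\mathbb R}$.*

*(b) Under $\mathbb P_{\theta_0,n}$, the estimator $\hat\theta_n$ exists with probability tending to one, and $\sqrt V(\hat\theta_n-\theta_0)\to N(0,I(\theta_0)^{-1})$ in law.*

*(c) We have*
$$\beta_{NP}=\mathbb P\big(N(0,1)>z_\alpha-u\sqrt{I(\theta_0)}\big),\qquad \beta_M=\mathbb P\big(N(0,1)>z_\alpha-u\sqrt{R(\theta_0)}\big).$$
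*If $d\ge5$ and $\theta_0$ is close enough to $\theta_c$, the efficiency $R(\theta_0)/I(\theta_0)$ of the mean test lies in $[c,1-c]$.*

**Remark 2.2.** At fixed $\theta_0$, Gaussian limits are a standard consequence of exponential decay [6, 19]. Theorem 2.2 supplies the behaviour of their variances near the transition.

### 2.5 Examples

The table compares lattices with the Curie–Weiss model as $t\downarrow0$ at $h=0$. The Curie–Weiss column follows from the formulas in [25].

| | Curie–Weiss | $\mathbb Z^d$, $d\ge5$ | $\mathbb Z^4$ |
|---|---|---|---|
| $m^2$ | $\sim3t$ | $\asymp t$ | $t^{1+o(1)}$ |
| $\chi$ | $\sim1/(2t)$ | $\asymp t^{-1}$ | $t^{-1+o(1)}$ |
| $\xi$ | not defined | $\asymp t^{-1/2}$ | $t^{-1/2+o(1)}$ |
| Fisher information | jumps from $0$ to $3/2$ | bounded, discontinuous | $t^{o(1)}$ |
| Efficiency of the mean test | $1$ | in $[c,1-c]$ | not treated |

### 2.6 Main contributions and future scopes

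The key step is Lemma 3.1. It says that if the spins on a set determine the sign of the boundary condition with high probability, then a double random current is likely to connect that set to the boundary. The bound survives the deletion, in one of the two currents, of edges touching the set. We can therefore apply Gaussian domination in the original lattice, and never need to estimate truncated correlations in a depleted one.

Several ideas have earlier sources. Lemma 3.1 is in the spirit of the information–percolation bounds of [1, 9, 22], which concern independent percolation. Capacity bounds for disconnection are familiar from the Gaussian free field [7, 16]. Connecting an explored current to the boundary or to the ghost vertex is the strategy of [6, 14]. Related recent work includes [21] on near-critical mass scaling in $d\ge4$ and [13] on supercritical double currents. Neither is used here, and we make no claim of priority on the line $\theta=\theta_c$.

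We do not obtain exact amplitudes, such as the predicted factor of two between the high and low temperature susceptibilities. We also do not prove that $I$ has a right limit at $\theta_c$, although we expect equality in (2.3). Our method does not identify the logarithmic corrections in $d=4$.

### 2.7 Outline

Section 3 states four lemmas and deduces the theorems. The lemmas are proved in the Appendix.

## 3. Proofs of main theorems

We use the following known facts.

**(F1)** [10] The plus state has the lattice symmetries, is right continuous in $(\theta,h)$, and satisfies $G(x)\to0$. For $h>0$ it is the only Gibbs state. By Griffiths' inequalities, $\langle\sigma_A\rangle$ is nonnegative and increases with the couplings and fields, and $\langle\sigma_A;\sigma_{A'}\rangle\ge0$.

**(F2)** The FKG, GHS [12] and Lebowitz [15] inequalities give
$$|\langle\sigma_A;\sigma_{A'}\rangle_n|\le\sum_{x\in A,\,y\in A'}\langle\sigma_x;\sigma_y\rangle_n\le\sum_{x\in A,\,y\in A'}G(x-y),\tag{3.1}$$
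$$\langle\sigma_x;\sigma_y\sigma_z\rangle\le m\big(G(x-y)+G(x-z)\big),\tag{3.2}$$
$$\langle\sigma_x\sigma_y;\sigma_z\sigma_w\rangle\le\langle\sigma_x\sigma_z\rangle\langle\sigma_y\sigma_w\rangle+\langle\sigma_x\sigma_w\rangle\langle\sigma_y\sigma_z\rangle-2m^4.\tag{3.3}$$

**(F3)** [10, 11] On even tori, in any constant field, the model is reflection positive in coordinate planes through sites and between sites. It also satisfies Gaussian domination:
$$\big\langle e^{\theta\,\sigma\cdot\Delta v}\big\rangle\le e^{\frac\theta2\,v\cdot(-\Delta v)}.\tag{3.4}$$
Letting the torus grow at $h>0$, and then letting $h\downarrow0$, gives both properties for the plus state, with $v$ finitely supported. The Messager–Miracle-Solé inequalities [17] give $G(\|x\|_1e_1)\le G(x)\le G(|x|e_1)$.

**(F4)** We have $m(\theta_c,0)=0$ [4]. By [3], $m\ge c(t^{1/2}+h^{1/3})$ for $t,h\in[0,1]$, and for $h>0$
$$m\le h\chi+m^3+m^2(\theta m'+h\chi).\tag{3.5}$$

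**(F5)** [8] As $s\downarrow0$, $\xi(\theta_c-s,0)\le Cs^{-1/2}$ if $d\ge5$, and $\xi(\theta_c-s,0)\le s^{-1/2-o(1)}$ if $d=4$.

We also use random currents [2, 12]. On a finite graph with couplings $J_e$, a current $\mathbf n$ assigns nonnegative integers to the edges. Its sources $\partial\mathbf n$ are the vertices of odd total current, and its weight is $w(\mathbf n)=\prod_eJ_e^{\mathbf n_e}/\mathbf n_e!$. With $\mathcal Z=\sum_{\partial\mathbf n=\emptyset}w(\mathbf n)$, the zero field model satisfies $\langle\sigma_A\rangle=\mathcal Z^{-1}\sum_{\partial\mathbf n=A}w(\mathbf n)$. A *sourceless random current* has law $w/\mathcal Z$ on $\{\partial\mathbf n=\emptyset\}$.

Write $a\leftrightarrow b$ for connection by edges with $\mathbf n_1+\mathbf n_2>0$. The switching lemma states that
$$\sum_{\substack{\partial\mathbf n_1=A\\ \partial\mathbf n_2=\{a,b\}}}w(\mathbf n_1)w(\mathbf n_2)=\sum_{\substack{\partial\mathbf n_1=A\triangle\{a,b\}\\ \partial\mathbf n_2=\emptyset}}w(\mathbf n_1)w(\mathbf n_2)\mathbf 1\{a\leftrightarrow b\}.\tag{3.6}$$
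It holds separately for each value of $\mathbf n_1+\mathbf n_2$, so it remains true for couplings of arbitrary sign.

The first lemma compares connectivity with information.

**Lemma 3.1.** *Consider a finite graph with nonnegative couplings, a vertex $\mathfrak g$, and a vertex set $Z\not\ni\mathfrak g$. Let $B$ be a set of edges, each with an endpoint in $Z$. Let $\mathbf n_1,\mathbf n_2$ be independent sourceless random currents, the first on the graph with $B$ deleted and the second on the full graph. Then, for every $f:Z\to\mathbb R$,*
$$\mathbb P(\mathfrak g\nleftrightarrow Z)^2\le\big\langle e^{-f\cdot\sigma}\mid\sigma_{\mathfrak g}=1\big\rangle,$$
*where the right side is computed on the full graph.*

The second lemma collects consequences of (F3).

**Lemma 3.2.** *Let $d\ge3$, $\theta\ge\theta_c/2$ and $h\ge0$.*

*(a) For finitely supported $f\ge0$, $\ \langle e^{-f\cdot\sigma}\rangle\le\exp\big(-m\|f\|_1+\mathcal E(f)/(2\theta)\big)$.*

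*(b) The limit defining $\xi$ exists, and $G(x)\le C[x]^{2-d}e^{-|x|/(2\xi)}$. Hence $\chi\le C(1+\xi^2)$.*

The third records standard properties of the weights.

**Lemma 3.3.** *Let $B$ be any finite set of edges.*

*(a) For a concatenation of walks, $\rho^B(\omega\omega')=\rho^B(\omega)\rho^{B\cup\bar\omega}(\omega')$.*

*(b) $\sum_{\omega:y\to z}\rho^B(\omega)\le(d+1)\langle\sigma_y\sigma_z\rangle$. The factor $d+1$ can be omitted if the walks end at their first visit to $z$.*

*(c) For $0<\theta_-\le\theta$, $\ \rho^B_{\theta,h}(\omega)\le(\theta/\theta_-)^{|\omega|}\rho^B_{\theta_-,0}(\omega)$.*

The last lemma is a finite size criterion. Call a walk *$(L,q)$-thin* if it ends on first reaching distance $L$ from its starting point and has capacity less than $q$. Put
$$\Phi(L,q)=\sup_{B,y}\ \sum_{\omega\ (L,q)\text{-thin},\ \omega_0=y}\rho^B(\omega).$$

**Lemma 3.4.** *Let $d\ge4$ and $\theta\ge\theta_c$, and suppose (2.2) holds. There is $L_0=L_0(d)$ such that, if $L\ge L_0$ is an integer, $0<q\le L^2$, $\kappa\ge4d\log L$ and $\Phi(L,q)\le e^{-\kappa}$, then*
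$$\xi^{-1}\ge\frac{c\min(m^2q,\kappa)}{L}.$$

### 3.1 Proof of Theorem 2.1

**Part (a).** Add a ghost vertex $\mathfrak g$ to $\Lambda_n$. Join it to each $y\in\Lambda_n$ with coupling $h+\theta\,\#\{z\sim y:z\notin\Lambda_n\}$. Then $\langle\cdot\rangle_n$ is the zero field model on this graph, conditioned on $\sigma_{\mathfrak g}=1$. By (3.6),
$$\langle\sigma_0;\sigma_x\rangle_n=\mathcal Z^{-2}\sum_{\partial\mathbf n_1=\{0,x\},\ \partial\mathbf n_2=\emptyset}w(\mathbf n_1)w(\mathbf n_2)\mathbf 1\{0\nleftrightarrow\mathfrak g\}.\tag{3.7}$$

Explore $\mathbf n_1$ from $0$ as follows. At the current vertex, examine the unexamined edges in order, with the ghost edge last, and traverse the first one carrying odd current. Stop on reaching $x$ or $\mathfrak g$. Until then, parity guarantees that such an edge exists. On the event in (3.7), the resulting walk $\omega$ reaches $x$ and examines no ghost edge.

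The walk equals $\omega$ exactly when $\mathbf n_1$ is odd on its edges and even on the rest of $\bar\omega$. Off $\bar\omega$ the current is then sourceless. Write $\mathcal Z^B$ for $\mathcal Z$ with $B$ deleted. The total weight of these currents, divided by $\mathcal Z$, is
$$\rho_n(\omega)=(\tanh\theta)^{|\omega|}(\cosh\theta)^{|\bar\omega|}\,\mathcal Z^{\bar\omega}/\mathcal Z.\tag{3.8}$$
In particular $\sum_\omega\rho_n(\omega)\le\langle\sigma_0\sigma_x\rangle_n\le1$. For a lattice edge $b\notin B$,
$$\mathcal Z^B/\mathcal Z^{B\cup\{b\}}=\cosh\theta\,\big(1+\tanh\theta\,\langle\sigma_b\rangle_n^{B\cup\{b\}}\big).$$
So (3.8) is the finite volume version of (2.1), and $\rho_n(\omega)\to\rho(\omega)$ for each fixed $\omega$.

Given $\omega$, the event in (3.7) forces every vertex of $\omega$ to be disconnected from $\mathfrak g$. This remains true after erasing $\mathbf n_1$ on $\bar\omega$. Every edge of $\bar\omega$ touches $\omega$, so Lemma 3.1 gives
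$$\langle\sigma_0;\sigma_x\rangle_n\le\sum_\omega\rho_n(\omega)\,\big\langle e^{-f_\omega\cdot\sigma}\big\rangle_n^{1/2}$$
for any functions $f_\omega$ supported on the respective walks.

Optimizing Lemma 3.2(a) over $f\ge0$ supported on a finite set $Z$ produces $f_Z$ with
$$\langle e^{-f_Z\cdot\sigma}\rangle\le\exp\big(-\theta m^2\operatorname{Cap}(Z)/2\big).$$
Fix $l$, and take $f_\omega=f_Z$ with $Z$ the set of vertices visited up to time $\min(l,|\omega|)$. Only finitely many such sets occur.

An admissible walk visits each vertex at most $d+1$ times. Testing with counting measure gives $\operatorname{Cap}(Z)\ge c|Z|^{1-2/d}$. Letting $n\to\infty$, we therefore get
$$G(x)\le\sum_{\omega\in\Omega(x),\,|\omega|\le l}\rho(\omega)e^{-\theta m^2\operatorname{Cap}(\omega)/4}+e^{-cm^2l^{1-2/d}}.$$
Since $m>0$, letting $l\to\infty$ proves (2.2).

**Parts (b) and (c).** A walk from $0$ to $x$ contains points $z_1,\dots,z_{|x|}$ with $|z_i|=i$, and thus $|z_i-z_j|\ge|i-j|$. Their counting measure has energy at most $C|x|$ if $d\ge4$, and at most $C|x|\log(2+|x|)$ if $d=3$. For $d\ge4$ this gives $\operatorname{Cap}(\omega)\ge c|x|$, which proves (b).

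For $d=3$ it gives $G(x)\le\exp(-cm^2|x|/\log(2+|x|))$. This is at most $[x]^{-4}$ once $|x|\ge Cm^{-2}\log^2(2/m)$. For smaller $x$, use $G(x)\le C[x]^{-1}$ from Lemma 3.2(b). Summing over $x$ and applying (F4) proves (c). ∎

**Remark 3.1.** Let $d\ge4$. By part (b) and (3.1), covariances of local functions decay exponentially, uniformly in $n$ and on compact subsets of $\{t,h\ge0\}\setminus\{(0,0)\}$. On these sets $\langle\sigma_A\rangle_n$ is therefore Lipschitz in $(\theta,h)$, uniformly in $n$ and in the position of $A$. By dominated convergence its derivatives also converge. Thus $m$ is continuously differentiable, one-sidedly on the boundary, with
$$\partial_hm=\chi,\qquad m'=\sum_x\langle\varepsilon_0;\sigma_x\rangle\le2d\,m\chi.\tag{3.9}$$
The last inequality follows from (3.2).

### 3.2 Proof of Theorem 2.2

By (F1) and (F4), we may take $m$ as small as needed, and $t\le Cm^2$. Put
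$$\ell=\lceil m^{-2}\rceil,\qquad \theta_-=\theta_c-m^2,\qquad \xi_-=\xi(\theta_-,0),\qquad S(x)=\langle\sigma_0\sigma_x\rangle_{\theta_-,0}.$$
Lemmas 3.2(b) and 3.3(c) give
$$S(x)\le C[x]^{2-d}e^{-|x|/(2\xi_-)},\qquad \rho^B_{\theta,h}(\omega)\le e^{C|\omega|/\ell}\rho^B_{\theta_-,0}(\omega).\tag{3.10}$$
We estimate $\Phi(L,q)$ by treating short and long walks separately. Fix an integer $k\ge1$. All the bounds below are uniform in $B$ and in the starting point $y$.

*Short walks.* By (3.10) and Lemma 3.3(b), walks of length less than $2k\ell$ ending at distance $L$ from $y$ have total weight at most
$$CL^d\exp\big(Ck-L/(2\xi_-)\big).\tag{3.11}$$

*One piece.* Let $\sum^*$ denote a sum over walks $\pi$ from $y$ with $\ell\le|\pi|<2\ell$. Apply (3.10), split the walk at the marked times $i,j\in\{1,\dots,|\pi|\}$, and use Lemma 3.3(a) and (b). This gives
$$\sum\nolimits^*\rho^B(\pi)\le C\|S\|_1,\tag{3.12}$$
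$$\sum\nolimits^*\rho^B(\pi)\sum_{i,j}\Gamma(\pi_i-\pi_j)\le C\|S\|_1^2\,(S*\Gamma)(0),\tag{3.13}$$
$$\sum\nolimits^*\rho^B(\pi)\sum_i\Gamma(\pi_i-z)\le C\|S\|_1\,(S*\Gamma)(z-y)\qquad(z\in\mathbb Z^d).\tag{3.14}$$

*Long walks.* A walk of length at least $2k\ell$ can be cut in exactly $\ell^k$ ways into $k$ initial pieces with lengths in $[\ell,2\ell)$ and a remainder. We sum over all cuts and divide by $\ell^k$. For a thin walk the endpoint has at most $CL^d$ possible values, so by Lemma 3.3(b) the sum over remainders contributes at most $CL^d$.

If the cuts occur at times $0=T_0<\dots<T_k$, define
$$E_j=\sum_{T_{j-1}<i,i'\le T_j}\Gamma(\omega_i-\omega_{i'}),\qquad E_j'=\sum_{0<i'\le T_{j-1}<i\le T_j}\Gamma(\omega_i-\omega_{i'}).$$
These are the energy of piece $j$ and its interaction with the earlier pieces.

**Part (a).** For $d\ge5$, (F5) and (3.10) give
$$\xi_-\le C/m,\qquad \|S\|_1\le C\ell,\qquad (S*\Gamma)(x)\le C[x]^{4-d}.$$
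Take $k=\lceil40d\log(1/m)\rceil$, so that $k\le\ell^{1/4}$ for small $m$.

The part of the walk before any piece has at most $2k\ell$ points, each of multiplicity at most $d+1$. Wherever these points $z$ lie, the sum of $[z-y]^{4-d}$ over them is at most $C(k\ell)^{4/d}\le C\ell$. Hence, for any fixed earlier pieces, (3.13) and (3.14) bound the weighted sum of $E_j+2E_j'$ over piece $j$ by $C\ell^2$.

Call piece $j$ *good* if $E_j+2E'_j\le K\ell$, where $K\ge1$. Given the earlier pieces, all choices of piece $j$ have total weight at most $C\ell$. By Markov's inequality the bad choices have total weight at most $C\ell/K$.

If $g$ pieces are good, their occupation measure has mass at least $g\ell$ and energy at most $gK\ell$. The walk then has capacity at least $g\ell/K$. Set $q=k\ell/(2K)$. Every cut of a long $(L,q)$-thin walk thus has more than $k/2$ bad pieces. Summing over the set of bad indices, and over the pieces from last to first, bounds the weight of these walks by
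$$CL^d\,\ell^{-k}\,2^k(C\ell)^kK^{-k/2}.$$
This is at most $CL^de^{-k}$ when $K$ is a large constant.

Take $L=\lceil Ak/m\rceil$, with the constant $A\ge1$ large enough that (3.11) is also at most $CL^de^{-k}$. For small $m$ we have $L_0\le L\le m^{-2}$ and $q\le L^2$. Consequently
$$\Phi(L,q)\le CL^de^{-k}\le e^{-k/2},\qquad k/2\ge4d\log L.$$
Lemma 3.4 gives $\xi^{-1}\ge ck/L\ge cm$. Lemma 3.2(b) now yields the stated bound on $G$, and $\chi\le Cm^{-2}$.

For the lower bounds, insert (3.9) and $h\le Cm^3$ into (3.5). This gives $m(1-m^2)\le Cm^3\chi$, first for $h>0$ and then, by Remark 3.1, for $h=0$. So $\chi\ge cm^{-2}$, and Lemma 3.2(b) gives $\xi\ge c/m$.

By (3.9), both $\partial_h(m^3)$ and $\partial_\theta(m^2)$ are bounded. Integrating first in $h$ along $\theta=\theta_c$, and then in $\theta$, gives $m\le C(t^{1/2}+h^{1/3})$. The reverse bound is in (F4).

Finally, letting $h\downarrow0$ in (3.5) gives $m'\ge(1-m^2)/(\theta m)$. Together with (3.9), this shows $m'\asymp1/m$ and $R\asymp1$ at $h=0$.

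**Part (b).** Write $\langle\sigma_x\sigma_z\rangle=G(x-z)+m^2$ in (3.3) and sum. We obtain
$$I\le C\sum_xG(x)^2+Cm^2\chi.\tag{3.15}$$
The first term is bounded for $d\ge5$ by Lemma 3.2(b). The second is absent for $\theta\le\theta_c$, and is bounded for $\theta>\theta_c$ by part (a). All edge covariances are nonnegative, so $I\ge1-\langle\sigma_0\sigma_{e_1}\rangle^2\ge c$.

For $\theta\le\theta_c$ the Gibbs state is unique, so local expectations converge as $\theta\uparrow\theta_c$. The same estimate bounds $\langle\varepsilon_0;\varepsilon_x\rangle$ by $C[x]^{4-2d}$ there. Dominated convergence gives $I(\theta)\to I(\theta_c)$.

Now let $\theta>\theta_c$, and put $F_x=\varepsilon_x-a\sigma_x$ for real $a$. Fix $j\ge2$. Apply reflection positivity in the plane $x_1=j/2$ to the centred sum of $F_x$ over a large cube in $\{x_1=0\}$. Dividing by the size of the cube and letting it grow gives
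$$\sum_{x:\,x_1=j}\langle F_0;F_x\rangle\ge0.$$
The same holds for $-j$. Sum over $|j|>r$, where $r\ge1$, bound the coefficient of $a^2$ by $\chi$, and optimize over $a$. The result is
$$\sum_{|x_1|>r}\langle\varepsilon_0;\varepsilon_x\rangle\ge\frac1\chi\Big(\sum_{|x_1|>r}\langle\varepsilon_0;\sigma_x\rangle\Big)^2.\tag{3.16}$$

By part (a), the sum of $G$ over any coordinate hyperplane is at most $C/m$. Thus (3.2) gives
$$0\le\sum_{|x_1|\le r}\langle\varepsilon_0;\sigma_x\rangle\le Cr.$$
The right side of (3.16) is therefore at least $R-Crm'/\chi\ge R-Crm$. Since all terms in $I$ are nonnegative,
$$I(\theta)-R(\theta)\ge\sum_{|x|\le r}\langle\varepsilon_0;\varepsilon_x\rangle-Crm.$$
Let $\theta\downarrow\theta_c$, using right continuity, and then let $r\to\infty$. This proves (2.3).

**Part (c).** For $d=4$, (F5) and (3.10) give
$$\xi_-\le m^{-1-o(1)},\qquad \|S\|_1\le m^{-2-o(1)},\qquad (S*\Gamma)(0)\le m^{-o(1)}.$$
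Fix $\eta\in(0,1)$, and take $k=\lceil50/\eta\rceil$, $L=\lceil m^{-1-\eta}\rceil$ and $q=m^\eta\ell$.

Every piece of a long $(L,q)$-thin walk has $E_j>m^{-\eta}\ell$, since otherwise that piece alone would have capacity at least $q$. By (3.13), pieces with this property have total weight at most $\ell m^{\eta-o(1)}$. Long thin walks therefore have weight at most $CL^4m^{50-o(1)}$.

The bound (3.11) is smaller than any power of $m$. Hence $\Phi(L,q)\le L^{-16}$ for small $m$, and Lemma 3.4 gives $\xi^{-1}\ge cm^{1+2\eta}$.

The lower bounds on $\chi$ and $\xi$ in part (a) hold also for $d=4$. As $\eta$ is arbitrary, $\xi=m^{-1+o(1)}$ and $\chi=m^{-2+o(1)}$. Integrating (3.9) and using (F4) gives $m=t^{1/2+o(1)}$. Finally $\sum_xG(x)^2\le C\log(2+\xi)$, so (3.15) and $I\ge c$ give $I=t^{o(1)}$. ∎

### 3.3 Proof of Theorem 2.3

Let $\theta_n\to\theta_0$ and $0\le h_n\to0$. By Remark 3.1 and monotonicity in the volume, local expectations at sites far from the boundary converge to those of the plus state at $(\theta_0,0)$. Covariances decay exponentially, uniformly in $n$. Hence
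$$V^{-1}\nabla^2Z_n(\theta_n,h_n)\to\Sigma:=\begin{pmatrix}I&m'\\ m'&\chi\end{pmatrix},\tag{3.17}$$
with entries evaluated at $(\theta_0,0)$. Here $I,\chi>0$ by (F1).

Put $W_n=V^{-1/2}(H-\mathbb EH,\,M-\mathbb EM)$, centred under $\mathbb P_{\theta_0,n}$. By (3.17) and Taylor's formula, $W_n$ is tight, and its Laplace transform converges to that of $N(0,\Sigma)$ on $\mathbb R\times[0,\infty)$. This set has nonempty interior, so $W_n\to N(0,\Sigma)$ in law.

**Part (a).** By (3.17), the log likelihood ratio at $u$ is $uW_{n,1}-u^2I/2+o(1)$. This is local asymptotic normality, which implies the stated convergence of experiments [24, Chapter 9].

**Part (b).** The equation for $u=\sqrt V(\hat\theta_n-\theta_0)$ is
$$W_{n,1}=V^{-1/2}\big(\partial_\theta Z_n(\theta_0+u/\sqrt V,0)-\partial_\theta Z_n(\theta_0,0)\big).$$
Its right side is increasing and converges locally uniformly to $Iu$. So a solution exists with probability tending to one, and it equals $W_{n,1}/I+o_P(1)$.

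**Part (c).** By Le Cam's third lemma, under the alternative $W_n$ converges to a normal law with mean $u(I,m')$ and covariance $\Sigma$. This gives both powers. For $d\ge5$ and $\theta_0$ near $\theta_c$, Theorem 2.2 gives $R\ge c$, $I-R\ge c$ and $I\le C$, which proves the last claim. ∎

## 4. Appendix

Section 4.1 proves the information bound, Section 4.2 the two auxiliary lemmas, and Section 4.3 the finite size criterion.

### 4.1 Proof of Lemma 3.1

In this proof $\langle\cdot\rangle$ is the zero field model on the finite graph. Let $U$ range over vertex sets containing $\mathfrak g$ and disjoint from $Z$. Let $W_U\ge0$ be the total weight of pairs of sourceless currents on the edges inside $U$ whose sum connects $U$. Define
$$F_U=\exp\Big(-\sum_{e\cap U\ne\emptyset}J_e\sigma_e\Big),\qquad r_U=\langle F_U\rangle.$$
Thus $r_U$ is the factor by which $\mathcal Z$ changes when the edges touching $U$ are deleted. Let $r_U^B$ be the corresponding factor for the graph without $B$.

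The cluster of $\mathfrak g$ equals $U$ exactly when both currents vanish on the edges leaving $U$ and their sum connects $U$. No edge of $B$ lies inside $U$. Therefore
$$\mathbb P(\mathfrak g\nleftrightarrow Z)=\sum_UW_U\,r_U^B\,r_U.$$
By the same decomposition, $\sum_UW_U(r_U^B)^2$ is the probability of this event when both currents live on the graph without $B$. It is thus at most one, and Cauchy–Schwarz gives
$$\mathbb P(\mathfrak g\nleftrightarrow Z)^2\le\sum_UW_Ur_U^2.\tag{4.1}$$

Now condition the spins on $\sigma_Z=\tau$. Contract $Z$ to one vertex $\ast$, discard the edges inside $Z$, and give each edge $yz$ with $y\notin Z$, $z\in Z$ the signed coupling $J_{yz}\tau_z$. The conditional mean of $\sigma_{\mathfrak g}$ is the correlation of $\sigma_{\mathfrak g}$ and $\sigma_\ast$ on this graph.

By (3.6), one minus the square of this correlation is the normalized signed weight of sourceless pairs with $\mathfrak g\nleftrightarrow\ast$. Decompose again by the cluster of $\mathfrak g$. The couplings inside $U$ are unchanged, so
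$$1-\langle\sigma_{\mathfrak g}\mid\sigma_Z=\tau\rangle^2=\sum_UW_U\,\langle F_U\mid\sigma_Z=\tau\rangle^2.$$
Average over $\tau$. Since $W_U\ge0$, Jensen's inequality gives
$$\sum_UW_Ur_U^2\le\big\langle\operatorname{Var}(\sigma_{\mathfrak g}\mid\sigma_Z)\big\rangle.\tag{4.2}$$

Let $p$ be the law of $\sigma_Z$ given $\sigma_{\mathfrak g}=1$. By spin flip symmetry, the right side of (4.2) equals
$$\sum_\tau\frac{2p(\tau)p(-\tau)}{p(\tau)+p(-\tau)}.$$
Comparing harmonic, geometric and arithmetic means bounds this by
$$\sum_\tau\sqrt{p(\tau)p(-\tau)}\le\frac12\sum_\tau\big(p(\tau)e^{-f\cdot\tau}+p(-\tau)e^{f\cdot\tau}\big)=\sum_\tau p(\tau)e^{-f\cdot\tau}.$$
Together with (4.1) and (4.2), this proves the lemma. ∎

### 4.2 Two auxiliary lemmas

**Proof of Lemma 3.2.**

(a) Take $r$ large, and let $v$ solve $-\Delta v=f/\theta$ in $\Lambda_r$, with $v=0$ outside. Then $-\theta\Delta v=f-\nu_r$ on $\mathbb Z^d$, where $\nu_r$ is the exit measure of simple random walk started from the measure $f$. Also $v\cdot(-\Delta v)\le\mathcal E(f)/\theta^2$. So (3.4) gives
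$$\big\langle e^{-f\cdot\sigma+\nu_r\cdot\sigma}\big\rangle\le e^{\mathcal E(f)/(2\theta)}.$$
The measure $\nu_r$ has mass $\|f\|_1$, and its largest atom tends to zero. Since $G(x)\to0$, the bounded variables $\nu_r\cdot\sigma$ converge in probability to $m\|f\|_1$. Letting $r\to\infty$ proves (a).

(b) Expanding (a) to second order gives $\operatorname{Var}(f\cdot\sigma)\le\mathcal E(f)/\theta$. With $f=\mathbf 1_{\Lambda_r}$ this reads
$$\sum_{y,z\in\Lambda_r}G(y-z)\le C(1+r)^{d+2}.$$
Reflection positivity and Cauchy–Schwarz show that $j\mapsto G(je_1)$ is log-convex. Being bounded, it is also nonincreasing. Take $r=\lfloor|x|/(2d)\rfloor$. By (F3), every term of the sum is then at least $G(x)$, so $G(x)\le C[x]^{2-d}$.

By log-convexity, the ratios $G((j+1)e_1)/G(je_1)$ increase to a limit, which is $e^{-1/\xi}$. Hence
$$G(x)\le G(|x|e_1)\le G(\lfloor|x|/2\rfloor e_1)\,e^{-|x|/(2\xi)}\le C[x]^{2-d}e^{-|x|/(2\xi)}.\qquad∎$$

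**Proof of Lemma 3.3.** Part (a) is immediate from (2.1). For (c), each factor in the product in (2.1) is nonincreasing in $\theta$ and $h$ by Griffiths' inequalities, and $\tanh\theta/\tanh\theta_-\le\theta/\theta_-$.

For (b), work in a large box with $B$ deleted. If $y\ne z$, apply the exploration of Section 3.1 to currents with sources $\{y,z\}$. Distinct walks stopped on reaching $z$ correspond to disjoint sets of currents. By (3.8) their total weight is at most $\langle\sigma_y\sigma_z\rangle_n^B\le\langle\sigma_y\sigma_z\rangle_n$.

The same argument for sourceless currents shows that loops from $z$, stopped at their first return, have total weight at most one. Both bounds pass to infinite volume by Fatou's lemma. An admissible walk from $y$ to $z$ consists of a possibly trivial walk to its first visit of $z$, followed by at most $d$ such loops. Part (a) completes the proof. ∎

### 4.3 Proof of Lemma 3.4

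A *cube of size $a$*, for $a\in\{1,2,4,\dots\}$, is a set $aL(v+[0,1)^d)\cap\mathbb Z^d$ with $v\in\mathbb Z^d$. Any two cubes are nested or disjoint. For a cube $Q$ of size one, let $Q^+$ be the set of points within distance $L$ of it.

Fix $|x|\ge4L$ and $\omega\in\Omega(x)$. Call a cube $Q$ of size one *charged* if $\operatorname{Cap}(\omega\cap Q^+)\ge q$. As in the proof of Frostman's lemma, choose a maximal family $\mathcal P$ of charged cubes such that every cube of size $a$ contains at most $a$ members of $\mathcal P$.

**Case 1: $|\mathcal P|\ge|x|/(4L)$.** For each $Q\in\mathcal P$, choose a measure on $\omega\cap Q^+$ with mass $q$ and energy at most $q$.

A given $Q$ has at most $C$ members of $\mathcal P$ within distance $4L$. By Cauchy–Schwarz, its mutual energy with each of them is at most $q$. For $j\ge2$, at most $C2^j$ members lie at distance between $2^jL$ and $2^{j+1}L$ from $Q$. Their mutual energies with $Q$ add up to at most
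$$Cq^2\sum_{j\ge2}2^j(2^jL)^{2-d}\le Cq^2L^{2-d}\le Cq,$$
because $d\ge4$ and $q\le L^2$.

The sum of these measures has mass $q|\mathcal P|$ and energy at most $Cq|\mathcal P|$. Thus $\operatorname{Cap}(\omega)\ge cq|\mathcal P|$. The walks in Case 1 contribute at most $\exp(-cm^2q|x|/L)$ to (2.2).

**Case 2: $|\mathcal P|<|x|/(4L)$.** Call a cube of size $a$ *full* if it contains exactly $a$ members of $\mathcal P$. By maximality of $\mathcal P$, every charged cube lies in a full cube. The maximal full cubes are disjoint, and their sizes sum to at most $|\mathcal P|$.

Cut $\omega$ into consecutive pieces by the following rule, starting at $0$.

- If the present point lies in a maximal full cube, of size $a$, follow $\omega$ until one step after its last visit to that cube, or until $\omega$ ends. Call this a *jump of size $a$*. Its displacement is at most $aL$, and each cube causes at most one jump.
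- Otherwise, the cube $Q$ of size one containing the present point is not charged. Follow $\omega$ until it has moved distance $L$. This piece lies in $Q^+$, so it is $(L,q)$-thin. If $\omega$ ends earlier, what remains is the *final piece*.

Suppose there are $s$ thin pieces. Adding displacements gives $|x|\le(s+1)L+|x|/4$, and hence $s\ge|x|/(2L)$. In particular, the jump sizes sum to at most $s$.

Encode a thin piece by one letter, and a jump of size $a$ by a second letter followed by $a-1$ copies of a third. The resulting word has length at most $2s$, so there are at most $3^{2s+1}$ possible words.

For a fixed word, sum over the pieces from last to first, using Lemma 3.3(a) and (b). The final piece contributes at most $d+1$, and each thin piece contributes at most $e^{-\kappa}$. A jump of size $a$ contributes at most
$$(d+1)(2aL+1)^d\le(CL^d)^a.$$
The total weight of the walks in Case 2 is therefore at most
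$$C\sum_{s\ge|x|/(2L)}\big(CL^de^{-\kappa}\big)^s\le Ce^{-\kappa|x|/(4L)}.$$
Here we used $CL^d\le L^{2d}\le e^{\kappa/2}$ for $L\ge L_0$.

Combining the two cases gives
$$G(x)\le e^{-cm^2q|x|/L}+Ce^{-\kappa|x|/(4L)}\qquad(|x|\ge4L).$$
Taking $x=re_1$ and letting $r\to\infty$ proves the lemma. ∎
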